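\documentclass[10pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{myclaim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dirmc}{\textsc{Directed Multicut}}
\newcommand{\subiso}{\textsc{Partitioned Subgraph Isomorphism}}
\newcommand{\rowc}{\textsc{Row Cover}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cov}{\mathrm{cov}}
\newcommand{\row}{\mathrm{row}}

\title{Directed multicut has an FPT $4$-approximation,\\ and any better ratio is $W[1]$-hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

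\begin{document}
\maketitle

\begin{abstract}
Pilipczuk and Wahlstr\"om proved that \dirmc{} is $W[1]$-hard when parameterized by the size $p$ of the cutset and the number $k$ of terminal pairs, even for $k=4$. We determine how well the problem can be approximated in FPT time. The best ratio is exactly $4$ for the parameter $p$, exactly $2$ for the parameter $p+k$, and exactly $2$ for the parameter $p$ in acyclic graphs. The lower bounds assume only $\mathrm{FPT}\neq W[1]$. The best ratio known before grew linearly with $k$, and the best lower bound was $59/58$, under Gap-ETH.

Under the Parameterized Inapproximability Hypothesis, we also show that the ratio $2-\eps$ is impossible for a constant number of pairs depending on $\eps$, and that $8/7-\eps$ is impossible for four pairs.
\end{abstract}

\section{Introduction}\label{sec:intro}
Cut problems have been a main source of techniques in parameterized complexity ever since Marx introduced important separators~\cite{marx-impsep}. One of the most general is \textsc{Multicut}. Its input is a graph, $k$ terminal pairs $(s_i,t_i)$, and a budget $p$, and it asks for at most $p$ nonterminal vertices that meet every path from $s_i$ to $t_i$, for every $i$. In undirected graphs the problem is FPT for the parameter $p$~\cite{bousquet,marx-razgon}. In directed graphs it is $W[1]$-hard~\cite{marx-razgon}, and Pilipczuk and Wahlstr\"om~\cite{pw} showed that four pairs suffice for hardness. This number is optimal: the problem is FPT for two pairs~\cite{dmwc} and, with randomization, for three~\cite{three}. In acyclic graphs it is FPT for the parameter $p+k$ and $W[1]$-hard for $p$ alone~\cite{dags}.

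The hardness of the exact problem is thus well understood, but much less is known about approximation. An \emph{$\alpha$-approximation} either returns a multicut of size at most $\alpha p$ or correctly reports that there is none of size at most $p$. In polynomial time one can achieve the ratios $k$ and $\Oh(p)$~\cite{gupta}, and the former is optimal for fixed $k$ under the Unique Games Conjecture~\cite{chekuri-madan,lee}. Chitnis and Feldmann~\cite{cf} gave an FPT $\lceil k/2\rceil$-approximation, which improves to $\lceil k/3\rceil$ when combined with~\cite{three}. They also excluded the ratio $59/58-\eps$ for four pairs under Gap-ETH. W\l{}odarczyk~\cite{wlodarczyk} proved lower bounds for a different objective, the number of separated pairs. We know of no earlier FPT approximation with a constant ratio, and of no constant lower bound based on $\mathrm{FPT}\neq W[1]$. The choice of hypothesis matters here, since refutations of ETH have recently been announced (see~\cite{after-eth}).

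\paragraph{Our results.}
We strengthen $W[1]$-hardness to hardness of approximation, with optimal constants. By ``hard to approximate within $\alpha$'' we mean that it is hard to distinguish instances with a multicut of size at most $p$ from instances with no multicut of size at most $\alpha p$.

\begin{theorem}\label{thm:lb}
For every $\eps>0$, it is $W[1]$-hard to approximate \dirmc{}
\begin{enumerate}
\item[(a)] within $4-\eps$, when parameterized by $p$;
\item[(b)] within $2-\eps$, when parameterized by $p+k$;
\item[(c)] within $2-\eps$ in acyclic graphs, when parameterized by $p$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:ub}
On inputs of size $n$, \dirmc{} has the following deterministic algorithms:
\begin{enumerate}
\item[(a)] a $4$-approximation running in time $2^{\Oh(p^4)}n^{\Oh(1)}$;
\item[(b)] a $2$-approximation running in time $2^{\Oh(kp^3)}n^{\Oh(1)}$;
\item[(c)] a $2$-approximation in acyclic graphs running in time $f(p)n^{\Oh(1)}$, for a computable $f$.
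\end{enumerate}
\end{theorem}

Together with the exact algorithm of~\cite{dags}, these theorems give the optimal FPT ratio in all four settings, unless $\mathrm{FPT}=W[1]$:
\begin{center}
\begin{tabular}{l|cc}
 & parameter $p+k$ & parameter $p$\\\hline
acyclic graphs & $1$ \cite{dags} & $2$\\
all directed graphs & $2$ & $4$
\end{tabular}
\end{center}

In Theorem~\ref{thm:lb}(b) the number of pairs grows with the parameter. To make it constant we use a stronger assumption, the Parameterized Inapproximability Hypothesis (PIH) of~\cite{doct}, which we recall in Section~\ref{sec:const}.

\begin{theorem}\label{thm:const}
Assume PIH, and let $\eps>0$. For the parameter $p$, \dirmc{} has
\begin{enumerate}
\item[(a)] no FPT $(2-\eps)$-approximation for $k$ pairs, for some constant $k=k(\eps)$;
\item[(b)] no FPT $(8/7-\eps)$-approximation for four pairs.
\end{enumerate}
\end{theorem}

Part (b) improves the constant $59/58$ and needs only a finer analysis of the construction in~\cite{pw}. We do not determine the optimal ratio for four pairs, or for any other single value $k\geq4$.

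\paragraph{Discussion.}
The reduction of~\cite{pw} encodes a choice by the position of a cut on a bidirected path. It compares two choices by sending two commodities across a grid, where a single deleted vertex may stop both. We keep both ideas. An approximate solution can avoid making a choice by cutting the path at both ends, at twice the price. Theorem~\ref{thm:ub}(b) shows that something similar is possible in every instance. With arbitrarily many pairs, a path can be used both before and after a bottleneck vertex, and we can then force four cuts.

For tight lower bounds, the grids must be almost free in a yes-instance and very expensive in a no-instance. We therefore let many commodities share one vertex, which is possible only if the grid does not let a commodity bypass its own cut. The \rowc{} problem of Section~\ref{sec:row} captures this restriction. Its hardness proof encodes a solution by linear forms, an idea from the work of Lin~\cite{lin} and of Karthik and Khot~\cite{kk} on approximating \textsc{Clique}. Like Baby PIH~\cite{baby}, it concerns short lists of values and not the fraction of satisfied constraints. This is what allows us to avoid PIH.

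On the algorithmic side, replacing part of an optimal solution by two important separators is familiar from the $2$-approximations in~\cite{doct,fpt-apx,symmetric}. Our task is to show that two separators can serve all $k$ commodities at once. The step from $2$ to $4$ uses iterative compression~\cite{rsv} and two copies of the graph, in the spirit of~\cite{mr-apx,doct}.

\paragraph{Organization and notation.}
Sections~\ref{sec:row} and~\ref{sec:hard} prove Theorem~\ref{thm:lb}, and Section~\ref{sec:const} proves Theorem~\ref{thm:const}. Section~\ref{sec:alg} proves Theorem~\ref{thm:ub} and can be read on its own.

We write $[n]=\{1,\dots,n\}$. A path may consist of one vertex. Our reductions start from \subiso{}. Its input is a graph $H$ with $m$ edges and no isolated vertices, and a graph $G$ whose vertices are partitioned into classes $V_i$, $i\in V(H)$. It asks for a homomorphism from $H$ to $G$ that maps each $i$ into $V_i$. The problem contains \textsc{Multicolored Clique}, so it is $W[1]$-hard for the parameter $m$.

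We will give vertices positive integer weights and declare some of them undeletable. To return to the unweighted problem, replace a vertex of weight $w$ by $w$ nonadjacent twins, and an undeletable nonterminal by $4p+1$ twins. This preserves acyclicity and all gaps up to $4$.

\section{Hardness for \rowc}\label{sec:row}

\begin{definition}
An instance of \rowc{} consists of a set $\cV$ of variables with domain $[n]$ and a set $\cC$ of constraints. A constraint $c$ has a scope $V_c\subseteq\cV$ with $|V_c|\geq2$ and a set of \emph{points} $\cP_c\subseteq[n]^{V_c}$ with the following property.
\begin{itemize}
\item[($\star$)] If two distinct points of $\cP_c$ agree on a variable, then one of them is strictly smaller than the other on all the remaining variables of $V_c$.
\end{itemize}
For $x\in V_c$ and $a\in[n]$, let $\row(c,x,a)=\{\pi\in\cP_c:\pi(x)=a\}$. By ($\star$), every row is linearly ordered.

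For a partial assignment $f$, let $\cov_c(f)$ be the least number of points of $\cP_c$ needed to hit the rows $\row(c,x,f(x))$ for all assigned $x\in V_c$. It is infinite if one of these rows is empty. The instance is \emph{satisfiable} if some total assignment $f$ has $f|_{V_c}\in\cP_c$ for all $c$. It is \emph{$(\eta,M)$-uncoverable} if $\sum_c\cov_c(f)\geq M|\cC|$ for every $f$ that assigns at least $\eta|\cV|$ variables.
\end{definition}

\begin{theorem}\label{thm:row}
For all constants $0<\eta<1\leq M$, it is $W[1]$-hard to distinguish satisfiable from $(\eta,M)$-uncoverable instances of \rowc{}, parameterized by $|\cV|+|\cC|$.
\end{theorem}

\paragraph{Construction.}
Let $(G,H)$ be an instance of \subiso{}. Identify $E(H)$ with $[m]$, and number the vertices and, separately, the edges of $G$ by integers in $[n_0]$. For $j\in[m]$, let $A_j\subseteq[n_0]$ be the set of edges of $G$ between the two classes joined by $j$. Let $A_0=\{0\}$.

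For distinct $j,l\in\{0,\dots,m\}$ and $u\in A_j$, define $\varphi_{jl}(u)$ as follows. If $j$ and $l$ are edges of $H$ with a common endpoint $i$, it is the endpoint of $u$ in $V_i$. Otherwise it is $0$. Then $(G,H)$ is a yes-instance if and only if there are $u_j\in A_j$ with
\begin{equation}\label{eq:consistent}
\varphi_{jl}(u_j)=\varphi_{lj}(u_l)\qquad\text{for all } j\neq l.
\end{equation}

Put
\[
\ell=\lceil 2M(m+1)/\eta\rceil,\qquad \delta=\eta/(2\ell^{m+1}),\qquad N=\big\lceil 2m^2(2/\delta^m)^{2^m}\big\rceil .
\]
Let $\Gamma$ be a set of $(m+1)N+1$ powers of two, namely $2,4,8,\dots$. For $W\subseteq\Gamma$, write $s(W)=\sum_{\sigma\in W}\sigma$ and $s_2(W)=\sum_{\sigma\in W}\sigma^2$.

The variables are the tuples $x=(\tau;W_0,\dots,W_m)$, where $\tau\in\Gamma$ and $W_0,\dots,W_m$ partition $\Gamma\setminus\{\tau\}$ into sets of size $N$. The values of $x$ are the vectors $(a_1,a_2,a_3)\in\{0,\dots,n_0s(\Gamma)^2\}^3$. We sort them by $a_2-2\tau a_1$, breaking ties arbitrarily, and use this order to identify them with $[n]$. We keep writing values as vectors.

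A constraint $c$ is given by a \emph{type} $j\in\{0,\dots,m\}$ and disjoint $N$-element sets $W_l\subseteq\Gamma$ for $l\neq j$. Let $B$ be the set of the remaining $N+1$ elements of $\Gamma$. The scope of $c$ consists of the variables $x_\tau=(\tau;W_0,\dots,W_m)$ with $\tau\in B$ and $W_j=B\setminus\{\tau\}$. For $u\in A_j$, let
\[
d_c(\tau,u)=\Big(u\tau,\;\;u\tau^2,\;\;\tau\sum_{l\neq j}\varphi_{jl}(u)\,s(W_l)\Big).
\]
For all $a\in\ZZ^3$ and $u\in A_j$, the map $x_\tau\mapsto a-d_c(\tau,u)$ is a point of $c$, provided that all its values lie in the domain. We call $u$ its \emph{slope}. Points of type $0$ are constant maps.

A point is determined by its slope and one of its values. Hence the construction takes FPT time, and $|\cV|+|\cC|$ depends only on $m$. To check ($\star$), let two distinct points $\pi,\pi'$ agree on $x_\tau$. Their slopes differ, say $u>u'$. For $\sigma\neq\tau$, the first two coordinates of $\pi(x_\sigma)-\pi'(x_\sigma)$ are $(u-u')(\tau-\sigma)$ and $(u-u')(\tau^2-\sigma^2)$. The key by which the values of $x_\sigma$ are sorted is therefore larger for $\pi$, by
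\[
(u-u')\big(\tau^2-\sigma^2-2\sigma(\tau-\sigma)\big)=(u-u')(\tau-\sigma)^2>0 .
\]

\paragraph{From a homomorphism to an assignment.}
Given $u_0,\dots,u_m$ satisfying~\eqref{eq:consistent}, assign to $(\tau;W_0,\dots,W_m)$ the value
\[
\Big(\sum_j u_j\,s(W_j),\;\;\sum_j u_j\,s_2(W_j),\;\;\sum_{j<l}\varphi_{jl}(u_j)\,s(W_j)\,s(W_l)\Big),
\]
which lies in the domain. Consider a constraint $c$ of type $j$, and let $a$ be the same expression with $B$ in place of $W_j$. By~\eqref{eq:consistent}, each $x_\tau$ receives $a-d_c(\tau,u_j)$. So the instance is satisfiable.

\paragraph{From a small cover to a homomorphism.}
Suppose that $f$ assigns at least $\eta|\cV|$ variables and $\sum_c\cov_c(f)<M|\cC|$. We first find many variables that need only one point per constraint.

Each variable lies in exactly one constraint of each type, so $(N+1)|\cC|=(m+1)|\cV|$. The constraints with $\cov_c(f)>\ell$ therefore contain at most $M(m+1)|\cV|/\ell\leq\eta|\cV|/2$ variables. Discard these variables. For every other constraint, fix a list of at most $\ell$ points that hit the required rows. Color each remaining assigned variable by a vector in $[\ell]^{m+1}$ that records, for each type, the number of a listed point hitting its row. A largest color class $\cG$ has at least $\delta|\cV|$ variables, and
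\begin{equation}\label{eq:onepoint}
\text{for every $c$ whose scope meets $\cG$, a single point of $c$ agrees with $f$ on $V_c\cap\cG$.}
\end{equation}

Next we find a cube in $\cG$. Let $W=(W_1,\dots,W_m)$ be a tuple of disjoint $N$-element subsets of $\Gamma$, and let $Z$ be the rest of $\Gamma$. For $\tau\in Z$, write $x(W,\tau)=(\tau;Z\setminus\{\tau\},W_1,\dots,W_m)$. For fixed $W$, these variables form the scope of a constraint of type $0$.

\begin{myclaim}
There are disjoint $(N+1)$-element sets $B_1,\dots,B_m\subseteq\Gamma$ and distinct elements $\tau_j^0,\tau_j^1\in B_j$ with the following property. For $e\in\{0,1\}^m$, let $W^e=(B_j\setminus\{\tau_j^{e_j}\})_{j\in[m]}$. Then $x(W^e,\tau_j^{e_j})\in\cG$ for all $e$ and all $j\in[m]$.
\end{myclaim}
\begin{proof}
Choose $W$ uniformly at random, and then distinct $\tau_1,\dots,\tau_m\in Z$ uniformly at random. If the $\tau_j$ were independent, Jensen's inequality would show that all $x(W,\tau_j)$ lie in $\cG$ with probability at least $\delta^m$. Requiring them to be distinct loses at most $m^2/N\leq\delta^m/2$.

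Let $B_j=W_j\cup\{\tau_j\}$. Conditioned on $B_1,\dots,B_m$, the tuple $(\tau_1,\dots,\tau_m)$ is uniform in $B_1\times\dots\times B_m$. So for some choice of the sets $B_j$, the successful tuples form a subset of density at least $\delta^m/2$ in this product.

We finish with the box argument of Erd\H{o}s~\cite{erdos}. Choose all $\tau_j^0,\tau_j^1\in B_j$ independently and uniformly. By $m$ applications of the Cauchy--Schwarz inequality, all $2^m$ tuples $(\tau_j^{e_j})_j$ are successful with probability at least $(\delta^m/2)^{2^m}$. This exceeds $m/(N+1)$, which bounds the probability that $\tau_j^0=\tau_j^1$ for some $j$.
\end{proof}

By~\eqref{eq:onepoint} for type $0$, the value $F(e)=f(x(W^e,\tau_j^{e_j}))$ does not depend on $j$. For a function on $\{0,1\}^m$, let $\Delta_j$ denote its value at $e_j=0$ minus its value at $e_j=1$. Put $t_j=\tau_j^1-\tau_j^0\neq0$ and $\theta_j=\tau_j^0+\tau_j^1$. The $\theta_j$ are distinct, being sums of disjoint pairs of powers of two.

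If $e$ and $e'$ differ only in coordinate $j$, then $x(W^e,\tau_j^{e_j})$ and $x(W^{e'},\tau_j^{e'_j})$ lie in the same constraint of type $j$. By~\eqref{eq:onepoint}, there is a slope $u_j(e)\in A_j$, independent of $e_j$, with
\[
\Delta_jF(e)=t_j\Big(u_j(e),\;\;\theta_ju_j(e),\;\;\sum_{l\in[m]\setminus\{j\}}\varphi_{jl}(u_j(e))\,\big(s(B_l)-\tau_l^{e_l}\big)\Big).
\]
Now use $\Delta_l\Delta_jF=\Delta_j\Delta_lF$ for $j\neq l$. The first two coordinates give
\[
t_j\,\Delta_lu_j\cdot(1,\theta_j)=t_l\,\Delta_ju_l\cdot(1,\theta_l).
\]
Since $\theta_j\neq\theta_l$, we get $\Delta_lu_j=0$. Thus every $u_j$ is constant on the cube. The third coordinate then gives $t_jt_l\,\varphi_{jl}(u_j)=t_lt_j\,\varphi_{lj}(u_l)$, which is~\eqref{eq:consistent}. This proves Theorem~\ref{thm:row}.

\section{Hardness for \dirmc}\label{sec:hard}
We describe one reduction with three variants, named after the parts of Theorem~\ref{thm:lb}. Let $d=4$ in variant (a), and $d=2$ in variants (b) and (c). A \emph{coloring} of a \rowc{} instance is a map $\chi:\cV\to\ZZ_r$, with $r\leq|\cV|$, that is injective on every scope.

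\begin{lemma}\label{lem:reduction}
For each variant and each $\eps=1/q$, where $q\geq10$ is an integer, there are constants $\eta,M,K$ with the following property. From a \rowc{} instance with a coloring, one can construct in FPT time an instance of \dirmc{} whose budget $p$ is bounded by a computable function of $|\cV|+|\cC|$, such that:
\begin{itemize}
\item if the input is satisfiable, there is a multicut of size at most $p$;
\item if the input is $(\eta,M)$-uncoverable, every multicut has size more than $(d-9\eps)p$.
\end{itemize}
In variant (b) there are at most $Kr^K$ terminal pairs. In variant (c) the graph is acyclic.
\end{lemma}

Theorem~\ref{thm:lb} follows from this lemma and Theorem~\ref{thm:row}, by taking $\chi$ to be a bijection. We now prove the lemma.

\paragraph{Templates.}
The reduction is laid out along a finite structure that depends only on $\eps$ and the variant. A \emph{template} consists of a set $\cN$ of \emph{nodes} and a set of \emph{threads}. A thread is a sequence $(v_1,\dots,v_8)$ of nodes together with a sign. Both signs are allowed in variants (a) and (b), and only the positive sign in variant (c). Each thread has its own seven arcs $v_iv_{i+1}$, called \emph{links}. In variants (a) and (c) the link $v_4v_5$ is \emph{wrapping}. All other links are \emph{ordinary}.

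Suppose that every node $v$ is given a finite set $\Pi(v)$ of integers. A positive thread is \emph{blocked} if there are $a_i\in\Pi(v_i)$ such that
\begin{align*}
&a_1<a_2<\dots<a_8 &&\text{in variant (b),}\\
&a_5<a_6<a_7<a_8\leq a_1<a_2<a_3<a_4 &&\text{in variants (a) and (c).}
\end{align*}
For a negative thread all inequalities are reversed. A thread that is not blocked is \emph{open}. The next lemma explains the values of $d$.

\begin{lemma}\label{lem:ramsey}
There is a constant $h_0$ such that every sequence of $h_0$ sets of integers, each of size less than $d$, has a subsequence of length $8$ that forms an open thread with some allowed sign.
\end{lemma}
\begin{proof}
By the pigeonhole principle and Ramsey's theorem, we can pass to $8$ sets of the same size $c<d$ such that, for every rank $t\in[c]$, the $t$-th smallest element strictly increases, strictly decreases, or stays constant along the subsequence. Call $t$ \emph{rising} in the first case and \emph{falling} in the second.

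In variant (b), blocking the positive thread requires a rising rank, and blocking the negative thread requires a falling rank. As $c\leq1$, one of the two is open.

In the other variants, suppose that the positive thread is blocked. As $c\leq3$, two of $a_1,\dots,a_4$ have the same rank $t$, and two of $a_5,\dots,a_8$ have the same rank $t'$. Both ranks are rising. If $t=t'$, then $a_i<a_j$ for some $i\leq4<j$, a contradiction. So there are two rising ranks, which is impossible in variant (c). In variant (a), blocking the negative thread as well would require two falling ranks, and hence $c\geq4$.
\end{proof}

We make this statement sparse by the random method of Ne\v{s}et\v{r}il and R\"odl~\cite{nr}.

\begin{lemma}\label{lem:template}
There is a template with the following properties.
\begin{enumerate}
\item[(T1)] The links form an acyclic multigraph, in which every thread is the only path from its first node to its last node.
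\item[(T2)] Whenever $\sum_v|\Pi(v)|\leq(d-\eps)|\cN|$, some thread is open.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $h=8h_0/\eps$ layers of $N$ nodes each, for large $N$. A \emph{candidate} is a thread with an allowed sign whose nodes lie in strictly increasing layers.

Fix $\Pi$ as in (T2), and call $v$ \emph{small} if $|\Pi(v)|<d$. At least an $\eps/4$ fraction of the nodes are small. If we pick one random node per layer, then with probability at least $\eps/8$ we pick at least $\eps h/8=h_0$ small nodes. By Lemma~\ref{lem:ramsey}, there are thus at least $\eps N^8/8$ open candidates made of small nodes. The set of these candidates depends only on which nodes are small and on the relative order of at most $3hN$ integers. So only $e^{\Oh(N\log N)}$ such sets arise.

Keep each candidate independently with probability $N^{1/h-7}$. By the Chernoff bound and a union bound, with probability tending to $1$ we keep at least $\eps N^{1+1/h}/16$ members of each of these sets.

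In the incidence graph of nodes and kept threads, the expected number of cycles through exactly $j$ threads is $\Oh\big(N^j(N^6N^{1/h-7})^j\big)=\Oh(N^{j/h})$. So with probability at least $1/2$ there are $\Oh(N)$ cycles with $j\leq h$. Delete one thread from each of them. For large $N$, every set still has a member, which gives (T2).

Links go up in the layers, so they form an acyclic graph whose paths have fewer than $h$ links. A second path between the ends of a thread $\kappa$ would contain a subpath that joins two distinct nodes of $\kappa$ and uses no link of $\kappa$. This would give a cycle through at most $h$ threads in the incidence graph. Hence (T1) holds.
\end{proof}

\paragraph{Construction.}
Fix such a template. Let $\cL$ be its set of ordinary links, and put
\[
L=|\cL|,\qquad \eta=\eps/(2L),\qquad M=4qL|\cN|/\eta .
\]
An \emph{index} is a pair $\iota=(z,x)$ with $z\in\ZZ_r^{\cL}$, $x\in\cV$ and $\sum_ez_e=\chi(x)$. There are $Z=r^{L-1}|\cV|$ indices. For $e\in\cL$, group the indices according to the coordinates of $z$ other than $e$, and call the groups \emph{$e$-fibers}. There are $r^{L-1}$ of them, and each contains exactly one index of each variable.

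We build a weighted graph $G'$. For every node $v$ and index $\iota$ it has a \emph{spine}. This is a path with undeletable vertices $(v,\iota,0),\dots,(v,\iota,n)$ and, for each $a\in[n]$, one vertex of weight $qL|\cC|$ between $(v,\iota,a-1)$ and $(v,\iota,a)$. We call the latter vertex \emph{position $a$}. Spines are bidirected in variants (a) and (b), and directed from $0$ to $n$ in variant (c).

For every positive thread $\kappa=(v_1,\dots,v_8)$ we add the following.
\begin{itemize}
\item For every ordinary link $e=vv'$ of $\kappa$, every $e$-fiber $\Phi$ and every constraint $c$, we add a \emph{junction}. It has one new vertex of weight $|\cV|$ for each point of $\cP_c$. For each $x\in V_c$ and $a\in[n]$, let $\iota$ be the index of $x$ in $\Phi$. We add a directed path that starts at $(v,\iota,a-1)$, visits the points of $\row(c,x,a)$ in decreasing order, and ends at $(v',\iota,a)$. If the row is empty, this path is a single arc.
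\item For every ordinary link $vv'$ of $\kappa$ and every $\iota$, we add an \emph{end arc} from $(v,\iota,n)$ to $(v',\iota,n)$.
\item In variants (a) and (c), for every $\iota$ we add an arc from $(v_4,\iota,n)$ to $(v_5,\iota,0)$. For every $\iota$ and $0\leq b\leq n$ we also add a new terminal pair $(s,t)$, with an arc from $s$ to $(v_1,\iota,b)$ and an arc from $(v_8,\iota,b)$ to $t$.
\item In variant (b), for every $z\in\ZZ_r^{\cL}$ we add a new terminal pair $(s,t)$. For all indices $\iota=(z,x)$ with this $z$, we add arcs from $s$ to $(v_1,\iota,0)$ and from $(v_8,\iota,n)$ to $t$.
\end{itemize}
For a negative thread we add the mirror image. The roles of $0$ and $n$ are exchanged, and the path of a row leads from $(v,\iota,a)$ through the points in increasing order to $(v',\iota,a-1)$. By this symmetry, it suffices to discuss positive threads below.

Let $S=|\cN|Z\cdot qL|\cC|$ be the cost of deleting one position on every spine, and let $p=(1+\eps)S$. The bounds on $p$, on the running time and on the number of pairs are immediate. In variant (c) the graph is acyclic by (T1) and ($\star$).

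\paragraph{From an assignment to a multicut.}
Let $f$ be a satisfying assignment. Let $X$ contain position $f(x)$ of every spine with an index $(z,x)$, and the point $f|_{V_c}$ of every junction of a constraint $c$. The points weigh $Lr^{L-1}|\cC||\cV|=LZ|\cC|\leq\eps S$ in total, so $X$ has weight at most $p$.

Suppose that a path in $G'-X$ joins a terminal pair of a positive thread $\kappa$. The spines that it visits trace a path from $v_1$ to $v_8$ in the template. By (T1), it crosses each link of $\kappa$ once and crosses no other link. Crossing an ordinary link $e$ can change only the coordinate $z_e$, and crossing a wrapping link does not change the index. The first and last spines have the same $z$, so $z$ never changes. Therefore the path enters and leaves each junction at variables of the same color. They belong to one scope, so they are equal. Thus the whole path uses a single index $\iota=(z,x)$.

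Let $a=f(x)$. Call $(v,\iota,b)$ \emph{early} if $b<a$, and \emph{late} otherwise. The path cannot go from an early to a late vertex along a spine or an end arc. Suppose that it does so through a junction of $c$. Then it enters by a row $a'\leq a$ of $x$ and leaves by a row $a''\geq a$ of $x$. By ($\star$), arcs between points never increase the $x$-coordinate, and arcs in rows of other variables strictly decrease it. So $a'=a''=a$, and the path traverses all of $\row(c,x,a)$. But this row contains a point of $X$.

Hence the path can go from early to late only across a wrapping link. In variant (b) this is a contradiction, as it leads from $(v_1,\iota,0)$ to $(v_8,\iota,n)$. In the other variants it leads from $(v_1,\iota,b)$ to $(v_4,\iota,n)$, which forces $b\geq a$, and then from $(v_5,\iota,0)$ to $(v_8,\iota,b)$, which forces $b<a$. So $X$ is a multicut.

\paragraph{From a multicut to a small cover.}
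Assume that the input is $(\eta,M)$-uncoverable, and let $X$ be a multicut consisting of deletable vertices. Let $\Pi_\iota(v)$ be the set of positions deleted from the spine of $v$ and $\iota$. Call $\iota$ \emph{cheap} if $\sum_v|\Pi_\iota(v)|\leq(d-\eps)|\cN|$.

\begin{myclaim}\label{cl:cheap}
For every cheap index $\iota=(z,x)$ there are $e(\iota)\in\cL$ and $a(\iota)\in[n]$ with the following property. For every constraint $c$ with $x\in V_c$, the set $X$ hits $\row(c,x,a(\iota))$ in the junction given by $e(\iota)$, the $e(\iota)$-fiber of $\iota$, and $c$.
\end{myclaim}
\begin{proof}
We omit $\iota$ from the notation. By (T2), some thread $\kappa=(v_1,\dots,v_8)$ is open, and we may assume that it is positive. If the claim fails, then for every ordinary link $vv'$ of $\kappa$ and every $a\in[n]$ we can \emph{jump} from $(v,a-1)$ to $(v',a)$ in $G'-X$.

Let $i<j$ be such that all links between $v_i$ and $v_j$ are ordinary. A \emph{run} from $(v_i,b)$ to the spine of $v_j$ proceeds as follows. Move towards $n$ until the next position is deleted, jump to the next spine, and repeat. Do not jump from the spine of $v_j$. On arriving at a vertex numbered $n$, follow end arcs to $(v_j,n)$. The run either reaches $(v_j,n)$, or it finds $b<a_i<\dots<a_j$ with $a_l\in\Pi(v_l)$ and stops at $(v_j,a_j-1)$.

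In variant (b), the run from $(v_1,0)$ reaches $(v_8,n)$, since $\kappa$ is open. This connects a terminal pair, a contradiction.

In the other variants, let the run from $(v_5,0)$ to the spine of $v_8$ end at $(v_8,b)$. Consider the run from $(v_1,b)$ to the spine of $v_4$. If it finds $b<a_1<\dots<a_4$, then $b<n$, so the first run found $a_5<\dots<a_8=b+1\leq a_1$, and $\kappa$ is blocked. Hence it reaches $(v_4,n)$. Joining the two runs by the arc of the wrapping link gives a path from $(v_1,b)$ to $(v_8,b)$, again a contradiction.
\end{proof}

If at most $\eps Z$ indices are cheap, then $X$ has weight at least $(1-\eps)(d-\eps)S$. Otherwise some link $e$ equals $e(\iota)$ for more than $\eps Z/L=2\eta Z$ cheap indices. Then at least $\eta r^{L-1}$ of the $e$-fibers contain at least $\eta|\cV|$ such indices each. In each of these fibers, the values $a(\iota)$ define a partial assignment $f$ of at least $\eta|\cV|$ variables. By Claim~\ref{cl:cheap}, the junctions of $e$ and this fiber contain at least $\sum_c\cov_c(f)\geq M|\cC|$ vertices of $X$. So the weight of $X$ is at least
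\[
\eta r^{L-1}\cdot M|\cC|\cdot|\cV|=\eta MZ|\cC|=4S .
\]
In both cases the weight is at least $(1-\eps)(d-\eps)S>(d-9\eps)p$. This proves Lemma~\ref{lem:reduction}, and with it Theorem~\ref{thm:lb}.

\section{Hardness for a constant number of terminal pairs}\label{sec:const}
The \emph{value} of a \subiso{} instance is the largest fraction of the edges of $H$ that can be mapped to edges of $G$ by choosing one vertex in each class. PIH asserts that, for some $\gamma<1$, no FPT algorithm distinguishes value $1$ from value at most $\gamma$.

We use a standard equivalent form: this holds for every $\gamma>0$, even if $H$ is regular and bipartite. To obtain it, make $H$ regular by expander replacement~\cite{py}, pass to the constraint--variable game, apply parallel repetition~\cite{rao} a constant number of times, and take the product of the resulting game with its transpose. We may assume that all classes have the same size.

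\paragraph{Many pairs.}
For Theorem~\ref{thm:const}(a), we produce \rowc{} instances with a constant number of colors, by adapting Feige's multi-prover system~\cite{feige}. Take $\eta$ and $M$ from variant (b) of Lemma~\ref{lem:reduction}. Let $r=\lceil(M+1)/\eta\rceil$ and $\gamma=1/r^2$.

There is one constraint for every tuple $\omega=(e_{\rho\sigma})_{1\leq\rho<\sigma\leq r}$ of edges of $H$. Write the left end of $e_{\rho\sigma}$ into a \emph{slot} $(\rho,\sigma)$ and its right end into a slot $(\sigma,\rho)$. The slots with first entry $\rho$ form \emph{block} $\rho$. The scope of $\omega$ is $x_1(\omega),\dots,x_r(\omega)$, where the variable $x_\rho(\omega)$ is named by $\rho$ and the contents of all slots outside block $\rho$. Its color is $\rho$.

A value of $x_\rho(\omega)$ chooses, for each slot outside block $\rho$, a vertex of the corresponding class. Values are ordered lexicographically, for one fixed order of the slots. A point of $\omega$ is a choice for all slots that maps every $e_{\rho\sigma}$ to an edge of $G$, viewed as the tuple of its $r$ restrictions. Two points that agree on $x_\rho(\omega)$ differ only in block $\rho$, which all other variables contain. This gives ($\star$). If $(G,H)$ has value $1$, the new instance is clearly satisfiable.

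Suppose that $(G,H)$ has value at most $\gamma$, and let $f$ assign an $\eta$ fraction of the variables. Since $H$ is regular, all variables lie in equally many constraints. So a random $\omega$ has at least $\eta r$ assigned variables in expectation.

Fix $\rho<\sigma$ and all edges of $\omega$ except $e_{\rho\sigma}=uv$. Then $x_\rho(\omega)$ depends only on $v$, and its value chooses a vertex of $V_v$. Likewise $x_\sigma(\omega)$ depends only on $u$, and its value chooses a vertex of $V_u$. If both variables are assigned and their rows share a point, these two vertices are adjacent. So this event has probability at most $\gamma$.

Finally, since $t-\binom t2\leq1$ for all $t$, the number $\cov_\omega(f)$ is at least the number of assigned variables minus the number of pairs whose rows share a point. Its expectation is thus at least $\eta r-\gamma\binom r2\geq M$. The instance is $(\eta,M)$-uncoverable, and Lemma~\ref{lem:reduction} gives Theorem~\ref{thm:const}(a).

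\paragraph{Four pairs.}
We use the four-pair instance of~\cite[Section~2]{pw}, with the weight constant of that construction set to $1$. We recall the features that we need. Let the classes of $G$ have size $n$.

The graph has a bidirected spine $Z^i$ for each $i\in V(H)$, and bidirected spines $X^{ij},Y^{ij}$ for each ordered pair with $ij\in E(H)$. Positions on $Z^i$ weigh $\deg_H(i)$, and the other positions weigh $1$. For $0\leq a\leq n$ there are arcs from vertex $a$ of $X^{ij}$ to vertex $a$ of $Z^i$, and from there to vertex $a$ of $Y^{ij}$.

Each edge $ij$ has an $n\times n$ grid. Its rows are the \emph{lines} of one of the pairs $(i,j)$, $(j,i)$, and its columns are the lines of the other. Line $a$ of $(i,j)$ forms a path from vertex $a$ of $X^{ij}$ to vertex $a-1$ of $Y^{ij}$. The crossing of line $a$ of $(i,j)$ with line $b$ of $(j,i)$ weighs $1$ if the $a$-th vertex of $V_i$ is adjacent to the $b$-th vertex of $V_j$. Otherwise it is undeletable.

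Every multicut must destroy all paths
\begin{enumerate}
\item[(i)] from vertex $0$ of $X^{ij}$ to vertex $n$ of $Z^i$;
\item[(ii)] from vertex $0$ of $Z^i$ to vertex $n$ of $Y^{ij}$;
\item[(iii)] from vertex $n$ of $X^{ij}$ to vertex $0$ of $Y^{ij}$.
\end{enumerate}
It is shown in~\cite{pw} that if $(G,H)$ has value $1$, then one position per spine and one vertex per grid form a multicut. Its weight is $7m$.

Now consider any multicut. By (i) and (ii), it deletes a position from every spine. Let $\psi(i)$ be a deleted position of $Z^i$. Call $(i,j)$ \emph{tight} if $X^{ij}$, $Z^i$ and $Y^{ij}$ lose exactly one position each, say $a$, $b$ and $c$. In that case (i) gives $a\leq b$ and (ii) gives $b\leq c$. If either inequality were strict, a path through $Z^i$ would violate (iii). So $a=b=c=\psi(i)$, and by (iii) the multicut hits line $\psi(i)$ of $(i,j)$.

Charge to the edge $ij$ the vertices deleted from its grid and its four $X$- and $Y$-spines, and one unit for each position deleted from $Z^i$ or $Z^j$. On the spines, each of $(i,j)$ and $(j,i)$ contributes $3$ if it is tight and at least $4$ otherwise. Each tight pair also has its line hit. So the edge is charged at least $8$, unless both pairs are tight and the crossing of their lines is deleted. In that case it is charged at least $7$, and $\psi$ maps $ij$ to an edge of $G$. Hence value at most $\gamma$ forces weight at least $(8-\gamma)m$. This proves Theorem~\ref{thm:const}(b).

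\section{Approximation algorithms}\label{sec:alg}
In this section an \emph{instance} is a directed graph $G$ with vertex sets $S_i,T_i$ for $i\in[k]$. A \emph{solution} is a set that meets every path from $S_i$ to $T_i$, for every $i$. All vertices may be deleted. To bring \dirmc{} into this form, replace each terminal by $4p+1$ twins. A solution of size at most $4p$ spares a twin of each terminal, so its nonterminal vertices form a multicut.

For $u\notin Z$, let $Q(u,Z)$ be the set of vertices that reach $u$ in $G-Z$. We call $Z$ an \emph{$A$--$u$ separator} if $u\notin Z$ and $A\cap Q(u,Z)=\emptyset$. Such a set may contain vertices of $A$. The following is the usual bound on important separators, applied in the reverse graph after adding a new vertex with arcs to $A$.

\begin{lemma}[\cite{cll,dmwc}]\label{lem:imp}
Given $G$, $A$, $u$ and $p$, one can compute in time $4^pn^{\Oh(1)}$ a family $\cF(A,u,p)$ of at most $4^p$ inclusion-minimal $A$--$u$ separators of size at most $p$ with the following property. For every $A$--$u$ separator $Z$ with $|Z|\leq p$, some $Y\in\cF(A,u,p)$ satisfies $|Y|\leq|Z|$ and $Q(u,Z)\subseteq Q(u,Y)$.
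\end{lemma}

The next lemma is a form of Marx's anti-isolation lemma (see~\cite{pw}), and is also known from fault-tolerant reachability~\cite{bcr}. We include its short proof.

\begin{lemma}\label{lem:rep}
Given $G$, vertex sets $E$ and $T$, and $p$, one can compute in time $4^pn^{\Oh(1)}$ a set $U\subseteq E$ of size at most $(p+1)4^{p+1}$ with the following property. If $|Z|\leq p$ and $G-Z$ has a path from $E$ to $T$, then it has a path from $U$ to $T$.
\end{lemma}
\begin{proof}
Add a vertex $t$ with arcs from all of $T$, and start with $U=E$. While some $u\in U$ lies in no member of $\cF(U,t,p+1)$, remove one such $u$. The final set has the required size.

Suppose that removing $u$ destroys the property for some $Z$. Then $u$ is the only vertex of $U$ that reaches $t$ in $G-Z$. So $Z\cup\{u\}$ is a $U$--$t$ separator, and $u$ has an out-neighbor in $Q(t,Z\cup\{u\})$. The separator $Y$ given by Lemma~\ref{lem:imp} must therefore contain $u$, a contradiction.
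\end{proof}

The main step is to find a set that replaces a part of an optimal solution at no more than twice the cost.

\begin{lemma}\label{lem:main}
Given an instance and $p$, one can compute in time $2^{\Oh(kp^2)}n^{\Oh(1)}$ a family $\mathcal Y$ of $2^{\Oh(kp^2)}$ vertex sets with the following property. For every minimum solution $X$ with $1\leq|X|\leq p$, there are $Y\in\mathcal Y$ and a nonempty $C\subseteq X$ such that $|Y|\leq2|C|$ and $(X\setminus C)\cup Y$ is a solution.
\end{lemma}
\begin{proof}
We describe a procedure that makes guesses about $X$, and let $\mathcal Y$ consist of its outputs over all guesses. Below we assume that the guesses are correct. If the procedure ever guesses a vertex $x\in X$, it \emph{stops} and outputs $\{x\}$, which satisfies the lemma.

The procedure may modify the instance. It does so only in such a way that $X$ remains a solution and every new solution is also an old one. In particular, $X$ remains a minimum solution. For $v\notin X$, the \emph{label} $\lambda(v)$ is the set of all $i$ such that $v$ is reachable from $S_i$ in $G-X$.

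Call a set \emph{closed} if no arc enters it. We work in rounds. Each round starts with a known closed set $D$ such that $C=X\cap D$ is nonempty, and initially $D=V(G)$. Note that every path ending in $D$ lies entirely in $D$. A round either produces the output or starts a new round with a strictly smaller $C$. So we may limit the procedure to $p$ rounds.

\medskip\noindent\emph{Splitting.}
To \emph{split} a set $Y$ disjoint from $X$, guess the labels of its vertices. For each $y\in Y$, add the out-neighbors of $y$ to $S_i$ for all $i\in\lambda(y)$, add $y$ to $T_i$ for all $i\notin\lambda(y)$, and delete the arcs leaving $y$.

The set $X$ remains a solution. Indeed, every vertex reachable from the new $S_i$ while avoiding $X$ has $i$ in its old label, and no vertex of the new $T_i\setminus X$ does. Moreover, every old path from $S_i$ to $T_i$ contains a new one. To see this, end the path at its first vertex $y\in Y$ with $i\notin\lambda(y)$, if there is one, and then keep only the part after the last deleted arc. Hence every new solution is an old one.

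\medskip\noindent\emph{Separating.}
The subroutine $\mathrm{Sep}(A,u)$ may be called when $u\in D\setminus X$ is reachable from $A$ in $G$ but not in $G-X$. Then $C$ is an $A$--$u$ separator. Guess $Y\in\cF(A,u,p)$ with $|Y|\leq|C|$ and $Q(u,C)\subseteq Q:=Q(u,Y)$. If $Y$ meets $X$, guess a common vertex and stop.

Otherwise, take any path from $A$ to $u$. Its last vertex in $C$ has an out-neighbor in $Q(u,C)$, so it belongs to $Q$. As $Q\subseteq D$, we get $\emptyset\neq X\cap Q\subseteq C$. Guess whether $X\cap Q=C$. If not, split $Y$, which makes $Q$ closed, and start a new round with $Q$ in place of $D$. If so, return $Y$. A returned set is nonempty and has the following properties.
\begin{enumerate}
\item[(S1)] $|Y|\leq|C|$, and every path from $A$ to $C$ meets $Y$.
\item[(S2)] Every $y\in Y$ lies in $D$ and is reachable from $A$ in $G-X$.
\end{enumerate}
Property (S1) holds because $C\subseteq Q$. For (S2), the minimality of $Y$ gives a path from $A$ to $u$ that meets $Y$ only in $y$. This path lies in $D$, and by (S1) its part before $y$ avoids $C$.

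We now describe a round, assuming that all calls to $\mathrm{Sep}$ return.

\medskip\noindent\emph{Step 1: the relevant commodities.}
Guess the set $I$ of all $i$ such that some path $P_i$ from $S_i$ to $T_i$ avoids $X\setminus C$. Since $X$ is minimum, $I$ is nonempty. For $i\in I$, let $E_i$ be the set of vertices of $D$ that are reachable from $S_i$ in $G$. The path $P_i$ meets $C$, so $E_i\cap C\neq\emptyset$. If $C\not\subseteq E_i$ for some $i\in I$, guess this $i$ and start a new round with the closed set $D\setminus E_i$. So assume that
\[
C\subseteq E:=\bigcap_{i\in I}E_i .
\]
Every vertex of $D$ that is reachable from $E$ belongs to $E$.

\medskip\noindent\emph{Step 2: targets.}
Let $G^*$ be $G$ without the arcs inside $D$. For $i\in I$, the last vertex of $P_i$ in $D$ belongs to $E$, and it reaches $T_i$ in $G^*-(X\setminus C)$. Apply Lemma~\ref{lem:rep} to $G^*$, $E$ and $T_i$. From the resulting set, guess a vertex $u_i\in E$ that reaches $T_i$ in $G^*-(X\setminus C)$. If $u_i\in X$, stop. Otherwise $u_i$ reaches $T_i$ in $G-X$, since a path in $G^*$ that starts in $D$ has no other vertex in $D$. Hence $i\notin\lambda(u_i)$.

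\medskip\noindent\emph{Step 3: one separator per commodity.}
For $i\in I$, let $A_i$ be the set of vertices $v\in E$ that can be reached from $S_i$ by a path with no other vertex in $E$. The other vertices of such a path lie in $D\setminus E$, so they avoid $X$. Thus every vertex of $A_i\setminus X$ has $i$ in its label. Moreover, every path from $S_i$ to $E$ meets $A_i$. So we may call $Y_i=\mathrm{Sep}(A_i,u_i)$.

Let $B=\bigcup_{i\in I}Y_i$. By (S2), we have $B\subseteq E\setminus X$, and every vertex of $Y_i$ has $i$ in its label. By (S1), every path from $S_i$ to $C$, for $i\in I$, meets $B$.

\medskip\noindent\emph{Step 4: two separators for all commodities.}
Guess $y\in B$ for which $\lambda(y)\cap I$ is inclusion-minimal, and guess an element $i$ of this nonempty set. Guess $B'=\{b\in B:i\in\lambda(b)\}$, and let $B''=B\setminus B'$. The vertex $u_i$ is reachable from $Y_i\subseteq B'$ in $G$. It is not reachable from $B'$ in $G-X$, since $i\notin\lambda(u_i)$. So we may call $Y'=\mathrm{Sep}(B',u_i)$.

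If $B''$ is empty, put $Y''=\emptyset$. Otherwise let $J=I\setminus\lambda(y)$. The label of every $b\in B''$ meets $J$, as otherwise $\lambda(b)\cap I$ would be a proper subset of $\lambda(y)\cap I$. In particular $J$ is nonempty, and we guess some $j\in J$. Since $y\in E$, it is reachable from $S_j$ in $G$. On the other hand, every vertex reachable from $B''\cup S_j$ in $G-X$ has a label that meets $J$, and $\lambda(y)$ does not. So we may call $Y''=\mathrm{Sep}(B''\cup S_j,y)$.

Output $Y=Y'\cup Y''$. By (S1), we have $|Y|\leq2|C|$, and every path from $B$ to $C$ meets $Y$. Now consider a path from some $S_l$ to $T_l$ that avoids $X\setminus C$. Then $l\in I$ and the path meets $C$. On its way to $C$ it meets $B$, and hence $Y$. So $(X\setminus C)\cup Y$ is a solution of the current instance, and therefore of the original one.

\medskip
A round makes at most $k+2$ calls to $\mathrm{Sep}$, guesses $k$ targets and one subset of a set of size at most $kp$, and splits at most one set of size at most $p$. This gives $2^{\Oh(kp)}$ possibilities per round, and $2^{\Oh(kp^2)}$ in total.
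\end{proof}

\paragraph{The parameter $p+k$.}
If the empty set is a solution, return it. Otherwise, if $p=0$, report failure. Otherwise, for every $Y\in\mathcal Y$ and $q\in[p]$ with $|Y|\leq2q$, recurse on $G-Y$ with budget $p-q$. If some call returns a solution, add the corresponding $Y$ and return the result. If none does, report failure.

Every returned set is a solution of size at most $2p$. If a solution of size at most $p$ exists, then by Lemma~\ref{lem:main} and induction the branch with $q=|C|$ succeeds. The recursion has depth at most $p$, which proves Theorem~\ref{thm:ub}(b).

\paragraph{The parameter $p$.}
Add the vertices of $G$ one at a time, and maintain a solution of size at most $4p$ for the instance induced by the vertices added so far. If one of these instances has no solution of size at most $p$, neither has the input. Adding the new vertex to the previous solution gives a solution $W$ with $|W|\leq4p+1$. It remains to compress $W$.

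Let $G$ now denote the current graph. Build $\widehat G$ from $G$ and a disjoint copy $G'$, where $v'$ is the copy of $v$. Add an arc from $t$ to $s'$ whenever $t\in T_i$ and $s\in S_i$ for some $i$. For each $w\in W$, require that all paths from $w$ to $w'$ be cut. For every $X\subseteq V(G)$, with copy $X'$, the graph $\widehat G-(X\cup X')$ has a path from $w$ to $w'$ if and only if $G-X$ has a walk from some $S_i$ through $w$ to $T_i$. Every walk from $S_i$ to $T_i$ meets $W$. Hence $X$ is a solution in $G$ if and only if $X\cup X'$ is a solution in $\widehat G$.

The new instance has at most $4p+1$ commodities. Run the $2$-approximation on it with budget $2p$, which takes time $2^{\Oh(p^4)}n^{\Oh(1)}$. If it fails, then $G$ has no solution of size at most $p$. Otherwise it returns at most $4p$ vertices, and their projection to $G$ is a solution. This proves Theorem~\ref{thm:ub}(a).

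If $G$ is acyclic, then so is $\widehat G$. Kratsch, Pilipczuk, Pilipczuk, and Wahlstr\"om~\cite{dags} solve \dirmc{} exactly in acyclic graphs, in FPT time for the budget plus the number of pairs. We attach new terminals to the vertices $w$ and $w'$, and use their algorithm with budget $2p$ in place of the $2$-approximation. This maintains a solution of size at most $2p$ and proves Theorem~\ref{thm:ub}(c).

\section{Conclusions}
Assuming only $\mathrm{FPT}\neq W[1]$, we have determined the optimal FPT approximation ratio of \dirmc{} for the parameters $p$ and $p+k$, in general and in acyclic graphs.

We leave two questions about a fixed number of pairs. First, what is the optimal ratio for a given $k\geq4$? Under PIH it lies between $8/7$ and $2$ and tends to $2$ as $k$ grows, but we do not know whether it is below $2$ for $k=4$. Second, can Theorem~\ref{thm:const} be proved without PIH? Our way around PIH lets an unbounded number of commodities share one vertex, so it does not apply when $k$ is constant.

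\end{document}
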